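\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\sn}{\mathsf n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

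\title[K-G-M system: asymptotic stability]{Asymptotic stability of standing waves\\ for the Klein-Gordon-Maxwell system:\\ the limit case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q60, 35B35, 35B40, 35J20}
\keywords{Klein-Gordon-Maxwell system, standing waves, asymptotic stability, tunnelling}

\begin{document}

\begin{abstract}
We study the radial dynamics of the nonlinear Klein-Gordon-Maxwell system near a standing wave whose frequency equals the mass. For nonnegative potentials admitting bound states, the radial field of largest binding energy is such a wave. Under a spectral condition, which we prove to be generic, we show that it is asymptotically stable: every radial solution starting close to it in the energy space converges locally to a standing wave. Charge in excess of that of the limit wave escapes by tunnelling through the Coulomb barrier, and the time this takes obeys Gamow's law.
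\end{abstract}
\maketitle

\section{Introduction}

A spherically symmetric charged scalar field produces no magnetic field. In the Coulomb gauge, with the electric potential $\phi$ vanishing at infinity, the nonlinear Klein-Gordon-Maxwell system in $\R\times\R^3$ then becomes
\begin{equation}\label{KGM}\tag{$\mathcal{KGM}$}
\begin{cases}
\partial_t\psi+i\phi\psi=p,\\
\partial_tp+i\phi p=\Delta\psi-\psi+f(|\psi|^2)\psi,\\
-\Delta\phi=\rho(\Psi):=-\Im(\bar\psi p),
\end{cases}
\qquad \Psi=(\psi,p).
\end{equation}
The mass and the coupling constant have been scaled to $1$: a nonlinearity $f_0$ with coupling $e$ corresponds to $f(s)=f_0(s/e^2)$. The phase space is the space $X=H^1_r(\R^3)\times L^2_r(\R^3)$ of complex radial pairs, with norm $\|\cdot\|$. With $F(s)=\int_0^sf$, the energy and the charge are
\[
\E(\Psi)=\frac12\int\big(|p|^2+|\nabla\psi|^2+|\psi|^2-F(|\psi|^2)+|\nabla\phi|^2\big)dx,\qquad \Q(\Psi)=\int\rho(\Psi)\,dx .
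\]
Standing waves $\psi=e^{-i\omega t}u(x)$ correspond to solutions of
\begin{equation}\label{stat}
-\Delta u+\big(1-(\omega-\phi)^2\big)u=f(u^2)u,\qquad -\Delta\phi=(\omega-\phi)u^2 .
\end{equation}

For $\omega<1$, system \eqref{stat} has been studied by variational methods since the work of Benci and Fortunato \cite{BF}; see \cite{DM,APP}. In the limit case $\omega=1$ the mass term disappears, and the wave is confined only by its own Coulomb potential. Solutions in the sense of distributions were found in \cite{APP}. Azzollini \cite{A} obtained finite energy solutions for the nonlinearity $u^{q-1}$, $3<q<6$. In physics these waves are called gauged Q-balls \cite{LSWW}. The computations in \cite{GNPS} show branches of them which end at $\omega=1$ with a finite charge.

The purpose of this theory is to describe a charged particle, and for that the waves must be stable. Orbital stability was proved for small coupling by Long \cite{L} and by Benci and Fortunato \cite{BF2}. Panin and Smolyakov \cite{PS} found numerically that the usual criterion $d\Q/d\omega<0$ fails for gauged Q-balls. A stronger property is asymptotic stability, which means that a perturbed wave radiates its excitation and settles down. It is known for a rigid charge coupled to the Maxwell field \cite{IKS}, and it was recently proved for the planar abelian Higgs vortex under equivariant perturbations \cite{LPPSS}. To our knowledge it has not been proved for any standing wave of \eqref{KGM}, and no stability result is available in the limit case.

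In this paper we prove asymptotic stability in the limit case. We also describe what happens to a wave carrying more charge than the branch of standing waves allows. We always assume
\begin{itemize}
\item[(f1)] $f\in C^2([0,\infty))$, $f(0)=0$ and $\sup_{s\ge0}\big(|f'(s)|+s|f''(s)|\big)<\infty$.
\end{itemize}
A \emph{limit wave} is a positive radial $u\in H^1$ solving \eqref{stat} with $\omega=1$ and $\phi\in\mathcal D^{1,2}$. We put $\Omega=1-\phi$ and $\Psi_u=(u,-i\Omega u)$. This is a critical point of
\[
\cS=\E-\Q ,
\]
the opposite of the binding energy. If we linearize \eqref{KGM} on fields of the form $e^{-it}(u+ae^{-i\lambda t}+\bar be^{i\lambda t})$, with potential $\phi+2\Re(ce^{-i\lambda t})$, we obtain
\begin{equation}\label{modes}
\mathsf J\,\Delta(a,b,c)^T=\mathsf M\,(a,b,c)^T,\qquad \mathsf J=\operatorname{diag}(1,1,-2),
\end{equation}
where, with $f$ and $f'$ evaluated at $u^2$,
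\[
\mathsf M=\begin{pmatrix}
1-(\Omega+\lambda)^2-f-u^2f'&-u^2f'&(2\Omega+\lambda)u\\
-u^2f'&1-(\Omega-\lambda)^2-f-u^2f'&(2\Omega-\lambda)u\\
(2\Omega+\lambda)u&(2\Omega-\lambda)u&-2u^2
\end{pmatrix}.
\]
By gauge invariance, $(u,-u,\lambda)$ is always a solution. We write $r=|x|$ and $\jr=\sqrt{1+r^2}$.

\begin{definition}
A \emph{trapped mode} of frequency $\lambda\ge0$ is a radial solution of \eqref{modes} in $\R^3$ which vanishes at infinity and satisfies $\int\jr^{-1}(|\nabla a|^2+|\nabla b|^2)\,dx<\infty$. A limit wave is \emph{regular} if its only nonzero trapped modes are the multiples of $(u,-u,0)$, with $\lambda=0$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $u_*$ be a regular limit wave such that $\Psi_*=\Psi_{u_*}$ is a local minimizer of $\cS$ in $X$, and put $\Q_*=\Q(\Psi_*)$. There is a $C^1$ curve $\omega\mapsto\Psi_\omega\in X$, defined near $\omega=1$, such that $\Psi_1=\Psi_*$, $\frac d{d\omega}\Q(\Psi_\omega)>0$, and $e^{-i\omega t}\Psi_\omega$ solves \eqref{KGM} when $\omega\le1$. Moreover there are $\eta_0,C>0$ with the following property.

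If $\Psi(0)\in X$ and $\eta:=\|\Psi(0)-\Psi_*\|\le\eta_0$, the solution of \eqref{KGM} is global and can be written as
\[
\Psi(t)=e^{-i\theta(t)}\big(\Psi_{\omega(t)}+z(t)\big),\qquad \theta,\omega\in C^1(\R),
\]
where
\begin{itemize}
\item[(i)] $|\omega(t)-1|+\|z(t)\|^2\le C\eta$ for all $t$, and $\int_0^\infty\|\jr^{-1}z(t)\|^2dt\le C\eta^{3/2}$;
\item[(ii)] as $t\to+\infty$, $\|\jr^{-1}z(t)\|\to0$, and $\omega(t)$ and $\dot\theta(t)$ converge to a number $\omega_+\le1$;
\item[(iii)] $\big|\Q(\Psi_{\omega_+})-\min\{\Q(\Psi(0)),\Q_*\}\big|\le C\eta^{3/2}$.
\end{itemize}
\end{theorem}

No decay of the data is required beyond finite energy, and the coupling is not treated as a perturbation. By (iii), to leading order a deficit of charge persists, while an excess is expelled. The profiles $\Psi_\omega$ with $\omega>1$ are metastable states. Their lifetime is given by the factor found by Gamow \cite{G} for $\alpha$-decay.

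\begin{theorem}\label{gamow}
In the setting of Theorem \ref{main}, fix $\sigma\in(0,1)$ and suppose that $q:=\Q(\Psi(0))-\Q_*\ge\eta^{5/4}>0$. For small $\eta$ there is a first time $T>0$ such that $\Q(\Psi_{\omega(T)})=\Q_*+\sigma q$. As $\eta\to0$, uniformly with respect to the data,
\[
\log T=(1+o(1))\,\frac{\Q_*}{2\sqrt{\omega(T)^2-1}}=(1+o(1))\,\Q_*\sqrt{\frac{\Q_*'}{8\sigma q}},\qquad \Q_*':=\frac{d}{d\omega}\Q(\Psi_\omega)\Big|_{\omega=1}.
\]
\end{theorem}

It remains to produce waves to which these theorems apply. Consider the conditions
\begin{itemize}
\item[(f2)] $F(s)\le s$ for $s\ge0$, that is, the potential energy is nonnegative;
\item[(f3)] $\E(\Psi)<\Q(\Psi)$ for some $\Psi\in X$.
\end{itemize}
They correspond to the positivity and hylomorphy conditions of \cite{BF2}. Fix any integer $j_0\ge2$, and let $\mathcal G$ be the Banach space of functions $g\in C^{j_0}([0,\infty))$ vanishing at $0$ and on $[1,\infty)$.

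\begin{theorem}\label{generic}
\begin{itemize}
\item[(i)] If {\rm(f1)--(f3)} hold, then $\cS$ attains its minimum over $X$ at $\Psi_u$, for some limit wave $u$.
\item[(ii)] If {\rm(f1)} holds, then for $g$ in a residual subset of $\mathcal G$ every limit wave of the nonlinearity $f+g$ is regular.
\end{itemize}
\end{theorem}

For example, let $f_0(s)=s/(1+s)$, which gives the flat potential $\frac12\log(1+|\psi|^2)$, and let $F_0(s)=\int_0^sf_0$. For $\Psi=e(u,-iu)$ we have $2\cS(\Psi)=e^2\int(|\nabla u|^2-F_0(u^2))+O(e^4)$, so (f3) holds for small $e$. Then $f+g$ satisfies (f1)--(f3) for all small $g\in\mathcal G$. For a generic such $g$, Theorems \ref{main} and \ref{gamow} hold for the ground state with no further assumption.

There are three difficulties in the proof. The linearized system has no spectral gap. The radiation produces a time-dependent long range potential, and the field of the wave attracts the radiation of opposite charge. Finally, for $\omega>1$ the curve $\Psi_\omega$ does not consist of solutions. We deal with the first two by localizing a virial identity in the time frequency: on each half of the frequency axis the Coulomb force has a sign, and it dominates all the errors at infinity. For the third we place the defect of $\Psi_\omega$ at the exit of the Coulomb barrier, and we use the Airy equation to show that it is negligible compared with the radiation it generates.

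Several of our tools have a history. The combination of virial estimates, compactness and a linear rigidity statement comes from Martel and Merle \cite{MM} and Kowalczyk, Martel and Mu\~noz \cite{KMM}. Lemma \ref{le:tunnel} is modelled on the use of the Fermi golden rule in \cite{SW,KMM}. The good threshold behaviour of slowly decaying repulsive potentials was observed by Yafaev \cite{Y}. The modulation argument follows \cite{W}. The approximation and comparison scheme in Theorem \ref{generic}(i) is that of \cite{APP,IR,A}, and the generic disappearance of embedded eigenvalues is familiar in linear problems \cite{AHS}.

Section \ref{sec:pre} contains preliminary results, and Section \ref{sec:ex} the proof of Theorem \ref{generic}. In Section \ref{sec:prof} we construct $\Psi_\omega$ and prove orbital stability. Section \ref{sec:dec} contains the main estimate, from which Theorems \ref{main} and \ref{gamow} are deduced in Section \ref{sec:end}.

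All functions are radial, and a prime on a function of $x$ denotes $\partial_r$. In estimates, $C$ and $c$ are positive constants whose values may vary.

\section{Preliminary results}\label{sec:pre}

For $z=(v,w)$ we put $\|z\|_j=\|\jr^jz\|$ and call $X_j$ the corresponding space. We also put
\[
\cA_0z=(w,\Delta v-v),\qquad \sn(\psi)=f(|\psi|^2)\psi,\qquad \Phi[\rho]=(-\Delta)^{-1}\rho .
\]
By Newton's formula,
\begin{equation}\label{newton}
|\Phi[\rho]|+r|\Phi[\rho]'|\le C\min\Big\{\int\frac{|\rho|}{|x|}\,dx,\ \frac1r\int|\rho|\,dx\Big\}.
\end{equation}
By Hardy's inequality, $\int|\rho(z)|/|x|\le C\|z\|\,\|z\|_{-1}$, and multiplication by a function $\chi$ has norm at most $C\sup(|\chi|+r|\chi'|)$ on $X_j$. From (f1), the Sobolev inequality and the radial bound $|v|\le C\|v\|_{H^1}/r$ we get
\begin{equation}\label{cubic}
|\sn''(\psi)|\le C|\psi|,\qquad \big\|\jr|v|^3\big\|_{L^2}\le C\|z\|^2\|z\|_{-1}.
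\end{equation}
Thus \eqref{KGM} is a perturbation of $\partial_t\Psi=\cA_0\Psi$ which is Lipschitz on bounded subsets of $X$. It has a unique local solution in $C(X)\cap C^1(L^2\times H^{-1})$. This solution conserves $\E$ and $\Q$, and it exists as long as its norm is bounded. With $\mathbb J(v,w)=(w,-v)$ and gradients taken in the real $L^2$ product, the system reads $\partial_t\Psi=\mathbb J\E'(\Psi)$, and $\mathbb J\Q'(\Psi)=-i\Psi$. The continuity equation $\partial_t\rho=-\operatorname{div}\Im(\bar\psi\nabla\psi)$ gives
\begin{equation}\label{ampere}
|\partial_t\phi|\le Cr^{-2}\|\Im(\bar\psi\nabla\psi)\|_{L^1}.
\end{equation}

Let $\cC_N$ be the space of continuous radial $h$ such that $\jr^Nh\to0$ at infinity, with norm $|h|_N=\sup\jr^N|h|$. A function is \emph{rapidly decreasing} if it is $O(r^{-N})$ at infinity for every $N$.

\begin{lemma}\label{le:comp}
Let $V$ be bounded and continuous, with $V\ge c\jr^{-4/3}$ for large $r$. If $h$ has polynomial growth and $-\Delta h+Vh$ is rapidly decreasing, so are $h$ and $h'$. If the lower bound holds everywhere, then $|(-\Delta+V)^{-1}g|_N\le C|g/V|_N$, with $C$ depending only on $c$ and $N$.
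\end{lemma}
\begin{proof}
For $N\in\R$ and $\Lambda$ large, $h_N=(\Lambda^2+r^2)^{-N/2}$ satisfies $|\Delta h_N|\le\frac c2\jr^{-4/3}h_N$. Compare $\pm h$ with $Ch_N+\eps h_{-M}$, where $M$ is large, and let $\eps\to0$. The bound on $h'$ follows from the equation.
\end{proof}

\begin{lemma}\label{le:ric}
Let $U>0$ be a bounded solution of $U''=WU$ on $[r_0,\infty)$, with $W>0$ continuous. Then $P=-U'/U$ satisfies
\[
\inf_{[r,\infty)}\sqrt W\le P(r)\le\sup_{[r,\infty)}\sqrt W .
\]
Consider a sequence of such equations and of points $r_n$, and put $k_n^2=W_n(r_n)$. If $k_n^{-2}W_n(r_n+y/k_n)$ is uniformly bounded for $y\ge0$ and tends to $1$ locally uniformly, then $P_n(r_n)/k_n\to1$.
\end{lemma}
\begin{proof}
Since $U$ is convex and bounded, $P\ge0$. Also $P'=P^2-W$. A solution of this equation starting above the supremum blows up, and one starting below the infimum becomes negative. Any limit of $P_n(r_n+y/k_n)/k_n$ is a bounded nonnegative solution of $P'=P^2-1$ on $[0,\infty)$, hence equals $1$.
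\end{proof}

We recall the reduction of \cite{BF,DM}. For real $u\in H^1_r$, the equation $-\Delta\phi=(1-\phi)u^2$ has a unique solution $\phi_u\in\mathcal D^{1,2}$. It satisfies $0\le\phi_u\le1$ and attains the maximum in
\begin{equation}\label{max}
\int\phi_uu^2=\max_{\chi\in\mathcal D^{1,2}}\int\big((2\chi-\chi^2)u^2-|\nabla\chi|^2\big).
\end{equation}
The functional $J(u)=\frac12\int(|\nabla u|^2+\phi_uu^2-F(u^2))$ is of class $C^1$, with gradient
\[
\mathcal F(u)=-\Delta u+\big((2-\phi_u)\phi_u-f(u^2)\big)u .
\]
For $N\ge2$, the implicit function theorem applied to $\phi=\Phi[(1-\phi)u^2]$ shows that $u\mapsto\jr\phi_u$ is smooth from $\cC_N$ to $L^\infty$.

In the rest of this section $u$ is a limit wave, $\phi=\phi_u$ and $Z=\Q(\Psi_u)/4\pi$. By elliptic regularity and the maximum principle, $u$ is a classical solution and $c/\jr\le\phi<1$. Since $f(u^2)=O(r^{-2})$, Lemma \ref{le:comp} shows that $u$, $u'$ and $\phi-Z/r$ are rapidly decreasing. Newton's formula and Lemma \ref{le:ric}, applied to $ru$, give
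\begin{equation}\label{tail}
cr^{-2}\le-\phi'\le Cr^{-2}\quad(r\ge1),\qquad u'/u\sim-\sqrt{2Z/r}\quad(r\to\infty).
\end{equation}
The linearization of $\mathcal F$ at $u$ is the symmetric operator
\[
\cL h=-\Delta h+(1-\Omega^2-f-2u^2f')h+2\Omega u\,c_h,\qquad c_h:=(-\Delta+u^2)^{-1}(2\Omega uh).
\]
We write it as
\begin{equation}\label{split}
\cL=-\Delta+V_1+\mathcal T,\qquad V_1=2Z/\jr,\qquad \mathcal T:\cC_N\to\cC_{N+2}\ \text{ bounded}.
\end{equation}

\begin{lemma}\label{le:fred}
Let $N\ge2$. Then $(-\Delta+V_1)^{-1}\mathcal T$ is compact on $\cC_N$, and $\cL$ is Fredholm of index $0$ from $\mathcal H_N:=\{h\in\cC_N:\Delta h\in\cC_{N+1}\}$ to $\cC_{N+1}$. Its kernel consists of rapidly decreasing functions. The kernel is trivial if and only if the trapped modes with $\lambda=0$ are the multiples of $(u,-u,0)$.
\end{lemma}
\begin{proof}
The first assertions follow from Lemma \ref{le:comp} and Ascoli's theorem. Let $\lambda=0$ in \eqref{modes}. Then $a-b$ solves the same linear radial equation as $u$, so it is a multiple of $u$. The other two equations say that $h=(a+b)/2$ satisfies $c=c_h$ and $\cL h=0$.
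\end{proof}

Now let $\lambda>0$ and $Y=(Y_1,Y_2,Y_3)=r(a,b,c)$. System \eqref{modes} becomes $\mathsf JY''=\mathsf MY$ on $(0,\infty)$, and it suffices to consider real solutions. The Wronskian
\[
\{Y,\tilde Y\}=Y'\cdot\mathsf J\tilde Y-Y\cdot\mathsf J\tilde Y'
\]
of two solutions is constant. It vanishes identically on the three-dimensional space $\cY$ of solutions with $Y(0)=0$. This space contains $Y^0=r(u,-u,\lambda)$. Up to rapidly decreasing coefficients, the system is
\begin{equation}\label{dec}
Y_1''=\Big(1-\big(1+\lambda-\tfrac Zr\big)^2\Big)Y_1,\qquad Y_2''=\Big(1-\big(1-\lambda-\tfrac Zr\big)^2\Big)Y_2,\qquad Y_3''=0 .
\end{equation}
The behaviour of these Whittaker equations is classical \cite{O}. A nonzero solution of the first has the form $c_1\cos(kr+c_2\log r+c_3)+o(1)$, with $c_1\ne0$ and $k^2=(1+\lambda)^2-1$, and this formula can be differentiated. We call such a function \emph{oscillating}. For the second equation there are three cases:
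\begin{itemize}
\item if $\lambda>2$, its nonzero solutions are oscillating, with $k^2=(1-\lambda)^2-1$;
\item if $\lambda=2$, they are unbounded, of size $O(r^{1/4})$, and have derivative $O(r^{-1/4})$;
\item if $\lambda<2$, it has two solutions whose logarithmic derivatives $\mu_\pm$ tend to $\pm\kappa$, where $\kappa=\sqrt{1-(1-\lambda)^2}$.
\end{itemize}

If $\lambda\ge2$, variation of constants gives a linear bijection between the solutions of the full system and those of \eqref{dec}, such that corresponding solutions differ by a rapidly decreasing function.

If $\lambda<2$, we use variation of constants for $Y_1,Y_3$ and write $(Y_2,Y_2')$ in the basis $(1,\mu_\pm)$. This gives a first order system whose matrix is $\operatorname{diag}(0,0,0,0,\mu_+,\mu_-)$ plus an integrable term. By Levinson's theorem \cite[Theorem 1.3.1]{E}, it has solutions $(\mathbf e_j+o(1))\exp\int^r\mu_j$, where the $\mu_j$ are the diagonal entries. Hence the solutions of polynomial growth form a space of dimension five. For these, $Y_2$ is rapidly decreasing by Lemma \ref{le:comp}, and $Y_1,Y_3$ differ from solutions of \eqref{dec} by rapidly decreasing functions. The rapidly decreasing solutions are the multiples of a single solution $D$, and
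\begin{equation}\label{Das}
D_2'/D_2\to-\kappa,\qquad D_1=o(D_2),\qquad D_3=o(rD_2).
\end{equation}

Let $\cD$ be the space of solutions such that $Y_1$ and $Y_3$ are rapidly decreasing, and so is $Y_2$ if $\lambda\ne2$. Its dimension is $1$, $2$ or $0$ according as $\lambda<2$, $\lambda=2$ or $\lambda>2$.

\begin{lemma}\label{le:modes}
For $\lambda>0$ the trapped modes correspond to the elements of $\cY\cap\cD$. A solution $Y\in\cY$ of polynomial growth belongs to $\cD$ provided that $Y_3=o(r)$ and $\int_1^\infty|Y_j'|^2\,dr/r<\infty$ for $j=1$ and, when $\lambda>2$, for $j=2$.
\end{lemma}
\begin{proof}
The integral conditions exclude oscillating components. Moreover $Y_3$ is a constant $c_0$ plus a rapidly decreasing function, and $0=\{Y,Y^0\}=2\lambda c_0$. This proves the second assertion, and it shows that trapped modes belong to $\cD$. The converse follows from the asymptotics above.
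\end{proof}

\section{Existence of a regular ground state}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{generic}(i)]
For $\Psi\in X$ and $\chi\in\mathcal D^{1,2}$ we have
\[
\int|\nabla\phi|^2\ge\int(2\chi\rho-|\nabla\chi|^2),\qquad |p|^2-2(1-\chi)\rho\ge-(1-\chi)^2|\psi|^2 .
\]
Taking $\chi=\phi_{|\psi|}$ gives $\cS(\Psi)\ge J(|\psi|)$, with equality if $\Psi=(u,-i(1-\phi_u)u)$ and $u\ge0$. So it is enough to minimize $J$ on $H^1_r$. By (f3), $\inf J<0$.

For $u\neq0$ and $R>0$ put $K(R)=\int|\nabla u|^2+\int_{r>R}\frac Rr u^2$. For $r\ge R$,
\begin{equation}\label{rad}
u(r)^2\le2\int_r^\infty|uu'|\,ds\le r^{-3/2}R^{-1/2}K(R).
\end{equation}
Hence $\int_{r>R}F(u^2)\le C_0R^{-2}K(R)^2$. The function $K(R)/R^2$ takes every positive value, so we can choose $R$ with $K(R)=R^2/(2C_0)$. We test \eqref{max} with $\chi=\min(1,R/r)$ and use (f2) for $r<R$. This gives
\[
2J(u)\ge K(R)-4\pi R-\int_{r>R}F(u^2)\ge\frac{R^2}{4C_0}-4\pi R .
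\]
Thus $J$ is bounded below, and $R\le C$ whenever $J(u)\le0$. By Hardy's inequality and \eqref{rad},
\begin{equation}\label{apriori}
J(u)\le0\quad\Longrightarrow\quad\int\Big(|\nabla u|^2+\frac{u^2}{\jr}\Big)\le C,\qquad u(r)^2\le Cr^{-3/2}\ \text{ for } r\ge1 .
\end{equation}

For small $\eps>0$, the weakly lower semicontinuous functional $J(u)+\frac\eps2\int u^2$ therefore has a minimizer $u_\eps\ge0$, and its minimum tends to $\inf J$. Along a sequence $\eps\to0$ we have $u_\eps\rightharpoonup u$ in $\mathcal D^{1,2}$. Since $\inf J<0$, we have $\int u_\eps^4\ge c$. By \eqref{apriori}, $\int_{r>R}u_\eps^4\le CR^{-1/2}$. Hence $u\ne0$.

The potentials $\phi_{u_\eps}$ are bounded in $W^{2,3}_{\rm loc}$. A subsequence converges locally uniformly to a solution of $-\Delta\phi=(1-\phi)u^2$ with $0\le\phi\le1$, and such a solution is positive. By superharmonicity, $\phi_{u_\eps}\ge c/\jr$ uniformly. Together with \eqref{apriori}, this gives $-\Delta u_\eps+cr^{-1}u_\eps\le0$ outside a fixed ball. By comparison, $u_\eps\le Cr^{-2}$ there. So $u_\eps$ is bounded in $H^1$ and $u$ minimizes $J$. It is positive by the strong maximum principle.
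\end{proof}

For the second part of the theorem we need two lemmas. By \eqref{tail}, a limit wave is strictly decreasing for large $r$, and it takes each small value only once. Consequently, a $C^1$ function compactly supported far from the origin can be written as $g(u^2)$, with $g\in C_c^1((0,1))$.

\begin{lemma}\label{le:nondeg}
For $g$ in a residual subset of $\mathcal G$, every limit wave of $f+g$ has $\ker\cL=\{0\}$.
\end{lemma}
\begin{proof}
Consider the $C^1$ map $(g,u)\mapsto\mathcal F(u)-g(u^2)u$ from $\mathcal G\times\mathcal H_N$ to $\cC_{N+1}$. We claim that its differential is onto when $u$ is a limit wave of $f+g$. By Lemma \ref{le:fred} and symmetry, the range of $\cL$ is the $L^2$-orthogonal of its kernel. So, if the claim fails, some $h\in\ker\cL\setminus\{0\}$ satisfies $\int\tilde g(u^2)uh=0$ for all $\tilde g\in\mathcal G$. Then $h=0$ for large $r$, and $\cL h=0$ gives $c_h=0$ there. Uniqueness for the ordinary differential system \eqref{modes} gives $h\equiv0$, a contradiction.

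Near these points the zero set is thus a separable $C^1$ manifold, and its projection on $\mathcal G$ is Fredholm of index $0$. The Sard-Smale theorem \cite{S} states that the critical values of a $C^1$ Fredholm map of index at most $0$, defined on a separable Banach manifold, form a meagre set. The lemma follows.
\end{proof}

Let $u$ be a limit wave of $f$ with $\ker\cL=\{0\}$. It continues to a $C^1$ family of solutions $u_g\in\mathcal H_N$ for the nonlinearities $f+g$, with $g$ small and $N$ as large as we wish. We denote by $\delta$ the derivative at $0$ in the direction $g$. Thus $\delta u=\cL^{-1}(g(u^2)u)$ and $\delta\phi=c_{\delta u}$.

\begin{lemma}\label{le:fgr}
Let $0<\lambda\le2$ and $D\in\cD\setminus\{0\}$. Let $Y$ be a solution of polynomial growth with $Y_1$ oscillating and $Y_2$ rapidly decreasing; if $\lambda<2$, we also allow $Y=D$. Then $\int_0^\infty\delta\mathsf M\,D\cdot Y\,dr\ne0$ for some $g\in\mathcal G$.
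\end{lemma}
\begin{proof}
The integral converges and is continuous with respect to the $C^1$ norm of $g$. If it vanishes on $\mathcal G$, it therefore vanishes for all $g\in C_c^1((0,1))$. Suppose that this is the case.

Take $r_n\to\infty$, with $|D_2(r_n)|\ge1$ if $\lambda=2$. Put $y=r-r_n$, fix $\xi\in C_c^\infty(\R)$, and define
\[
\xi_n=2u(r_n)^2\xi(y),\qquad h_n=\frac{-\Delta\xi_n+u^2\xi_n}{2\Omega u},\qquad g_n(u^2)=\frac{\cL h_n}u .
\]
Since $c_{h_n}=\xi_n$, the function $\cL h_n$ has compact support. So $g_n\in C^1_c((0,1))$ is well defined for large $n$, and in this direction $\delta u=h_n$ and $\delta\phi=\xi_n$.

By \eqref{tail} and the equations, $u(r_n+y)/u(r_n)$ and $\Omega(r_n+y)$ tend to $1$ in $C^3_{\rm loc}$. Hence $g_n(u^2)\to\xi^{(4)}(y)$ in $C^1$, and
\[
u^2g_n'(u^2)=\frac u{2u'}\,\partial_r\big(g_n(u^2)\big)=-\sqrt{\frac{r_n}{8Z}}\,\big(\xi^{(5)}(y)+o(1)\big).
\]
All the other terms of $\delta\mathsf M$ are bounded, and those in its third row and column are $O(u(r_n))$. The leading term of $\delta\mathsf M\,D\cdot Y$ is therefore $-u^2g_n'(u^2)(D_1+D_2)(Y_1+Y_2)$.

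We divide the integral by $\sqrt{r_n}\,D_2(r_n)$, and once more by $D_2(r_n)$ if $Y=D$. Using \eqref{Das}, or $D_2'\to0$ when $\lambda=2$, we obtain along a subsequence
\[
\int\xi^{(5)}\Theta\,dy=0,\qquad \Theta(y)=e^{-\kappa y}\cos(ky+y_0)\quad\text{or}\quad\Theta(y)=e^{-2\kappa y}.
\]
Here $\kappa=0$ if $\lambda=2$, and the second case occurs only for $Y=D$, when $\kappa>0$. Since $\xi$ is arbitrary, $\Theta$ is a polynomial, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}(ii)]
There are no nonzero trapped modes with $\lambda>2$. By Lemmas \ref{le:fred} and \ref{le:nondeg} and by separability, it is enough to work near one nonlinearity, which we call $f$, one limit wave $u$ with $\ker\cL=\{0\}$, and one $\lambda\in(0,2]$ with $\cY\cap\cD\ne\{0\}$. We must show that the mode persists only for a meagre set of $g$. We treat the frequencies in $(0,2)$ and the frequency $2$ separately.

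The space $\cY$ depends in a $C^1$ way on the parameters, and so does $\cD$. Indeed, for $\lambda<2$, write the equation as a first order system on $[1,\infty)$, acting on functions which are $O(e^{-\kappa r/2})$. Its limit matrix has no eigenvalue of real part $-\kappa/2$. So $\cD$ is the kernel of a surjective operator which is $C^1$ in $(g,\lambda)$. For $\lambda=2$, the solutions of \eqref{dec} and their derivatives in $Z$ have polynomial growth, while the remainder is $C^1$ in $g$ with weight $r^N$. For large $N$ we can therefore differentiate the variation of constants formula.

Let $D\in\cY\cap\cD$ be nonzero, and let $Y\in\cY$ be as in Lemma \ref{le:fgr}. Continue $D$ as an element of $\cD$ and $Y$ as an element of $\cY$. Then $\{\delta D,Y\}'=\delta\mathsf M\,D\cdot Y$ and $\{D,\delta Y\}(0)=0$. The constructions above give $\{\delta D,Y\}\to0$ at infinity. Hence
\begin{equation}\label{var}
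\delta\{D,Y\}=-\int_0^\infty\delta\mathsf M\,D\cdot Y\,dr\quad\text{is a nonzero functional of }g.
\end{equation}
Put $Y^1=D$ at the base point and complete to a basis $Y^0,Y^1,Y^2$ of $\cY$. The solutions $Y^1,Y^2$ are continued as elements of $\cY$.

\emph{Case $\lambda<2$.} The kernel of $\{D,\cdot\}$ is the five-dimensional space of solutions of polynomial growth, so $Y^2$ belongs to this space. Its first component is oscillating. Otherwise Lemma \ref{le:modes} would give $Y^2-\mu Y^0\in\cD=\R D$ for some $\mu$. Thus \eqref{var} applies to every nonzero combination of $Y^1$ and $Y^2$. This means that
\[
(g,\lambda)\mapsto\big(\{D,Y^1\},\{D,Y^2\}\big)
\]
is a submersion. It vanishes whenever there is a trapped mode. Its zero set is a manifold of codimension two, whose projection on $\mathcal G$ is Fredholm of index $-1$. By the Sard-Smale theorem the image is meagre.

\emph{Case $\lambda=2$.} Choose $\tilde D\in\cD$ with $\{D,\tilde D\}=1$. Adding a multiple of $D$ to $Y^2$, we may assume that $\{\tilde D,Y^2\}=0$. Since also $\{D,Y^2\}=0$, the second component of $Y^2$ is rapidly decreasing. The first one is oscillating, for otherwise some $Y^2-\mu Y^0$ would be rapidly decreasing, hence zero. The function
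\[
\{D,Y^1\}\{\tilde D,Y^2\}-\{D,Y^2\}\{\tilde D,Y^1\}
\]
of $g$ vanishes whenever $\cY\cap\cD\neq\{0\}$. Its differential at the base point is $\delta\{D,Y^2\}$, which is not zero by \eqref{var}. So it vanishes locally on a hypersurface.
\end{proof}

\section{Metastable profiles and orbital stability}\label{sec:prof}

From now on $u_*$ is as in Theorem \ref{main}, $\phi_*=\phi_{u_*}$, and $\Omega$, $Z$, $\cL$, $\mathcal T$ refer to $u_*$. We write $\cS''=\cS''(\Psi_*)$. The linearized charge density is $\rho_1(z)=u_*(\Omega\Re v-\Im w)$. The Hessian does not control the $L^2$ norm, so we introduce
\[
\|z\|_H^2=\int\Big(|\nabla v|^2+\frac{|v|^2}{\jr}+|w+iv|^2\Big),\qquad c\|z\|_{-1}\le\|z\|_H\le C\|z\| .
\]

\begin{lemma}\label{le:coer}
If $z\in X$ and $\int u_*\Im v=0$, then $\cS''[z,z]\ge c\|z\|_H^2$.
\end{lemma}
\begin{proof}
We have
\begin{align*}
\cS''[z,z]={}&\int\big(|\nabla v|^2+(1-\Omega^2)|v|^2+|w+i\Omega v|^2\big)\\
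&+\int\big(|\nabla\Phi[\rho_1(z)]|^2-f(u_*^2)|v|^2-2u_*^2f'(u_*^2)(\Re v)^2\big).
\end{align*}
The first integral is equivalent to $\|z\|_H^2$. The second is weakly continuous on the completion of $X$ for this norm. The form is nonnegative because $\Psi_*$ is a local minimizer. So, if the lemma fails, the completion contains some $z\ne0$ with $\cS''z=0$ and $\int u_*\Im v=0$. With $\varphi=\Phi[\rho_1(z)]$, the equation $\cS''z=0$ says that $w=-i\Omega v+i\varphi u_*$ and that $(v,\bar v,\varphi)$ is a trapped mode with $\lambda=0$. By regularity, $\varphi=0$ and $v\in i\R u_*$. Hence $z=0$, a contradiction.
\end{proof}

For $\omega>1$ the effective potential $V^0_\omega=1-\omega^2+2Z/\jr$ is negative at infinity. We modify it near and beyond its zero. Put
\[
k=\sqrt{\omega^2-1},\qquad L=\frac{2Z}{k^2},\qquad \ell=\Big(\frac{L^2}{2Z}\Big)^{1/3}.
\]
Here $L$ is the width of the Coulomb barrier, and $\ell$ is chosen so that $\ell^2V_\omega^0(L+\ell y)\to-y$ as $\omega\downarrow1$. Fix a smooth function $m$ with $m(t)\ge\max(t,\frac12)$, $m(t)=\frac12$ for $t\le0$ and $m(t)=t$ for $t\ge1$. Define
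\[
V_\omega=\ell^{-2}m(\ell^2V_\omega^0)\ \text{ if }\omega>1,\qquad V_\omega=V^0_\omega\ \text{ if }\omega\le1,\qquad B_\omega=V_\omega-V^0_\omega .
\]
From here on $\delta=|\omega-1|$. For small $\delta$ one checks directly that
\begin{equation}\label{V}
V_\omega\ge c\jr^{-4/3},\qquad V_\omega\ge c\,\delta^{1/3}\jr^{-1},\qquad|V_\omega-V_1|\le C\delta .
\end{equation}
For $\omega>1$ we also have $|\partial_\omega B_\omega|\le C$, and $B_\omega$ is supported in $r\ge L-2\ell$.

\begin{proposition}\label{pr:prof}
For $\omega$ near $1$ there are positive functions $u_\omega$, with $u_1=u_*$, such that
\begin{equation}\label{prof}
-\Delta u_\omega+\big(1-\Omega_\omega^2-f(u_\omega^2)+B_\omega\big)u_\omega=0,\qquad\Omega_\omega:=\omega-\phi_\omega,\quad\phi_\omega:=\omega\phi_{u_\omega}.
\end{equation}
The maps $\omega\mapsto u_\omega,\Delta u_\omega\in\cC_{20}$ and $\omega\mapsto\Psi_\omega:=(u_\omega,-i\Omega_\omega u_\omega)\in X_{15}$ are $C^1$, and $\frac d{d\omega}\Q(\Psi_\omega)>0$.
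\end{proposition}
\begin{proof}
Let $G_\omega=(-\Delta+V_\omega)^{-1}$ and $2\le N\le30$. By \eqref{V} and Lemma \ref{le:comp}, $G_\omega$ has norm $O(1)$ from $\cC_{N+2}$ to $\cC_N$, and norm $O(\delta^{-1/3})$ from $\cC_{N+1}$ to $\cC_N$. Since $G_1$ maps $\cC_{N+2}$ to $\cC_{N+1}$, the operator $G_\omega-G_1=G_\omega(V_1-V_\omega)G_1$ has norm $O(\delta^{2/3})$ from $\cC_{N+2}$ to $\cC_N$. By Lemma \ref{le:fred}, $I+G_1\mathcal T$ is invertible. Therefore $\cL_\omega=-\Delta+V_\omega+\mathcal T$ has the inverse $(I+G_\omega\mathcal T)^{-1}G_\omega$, which satisfies the same three bounds.

For $u=u_*+h$, equation \eqref{prof} is
\[
\mathcal F(u)+(V_\omega-V_1)u+(\omega^2-1)(2-\phi_u)\phi_uu=0 .
\]
This has the form $\cL_\omega h+\mathcal N_\omega(h)=d_\omega$, where $|d_\omega|_{32}\le C\delta$ and $\mathcal N_\omega(0)=0$, and where $\mathcal N_\omega'(h)$ has norm at most $C(|h|_N+\delta)$ from $\cC_N$ to $\cC_{N+1}$. The map $h\mapsto\cL_\omega^{-1}(d_\omega-\mathcal N_\omega(h))$ is a contraction of the ball $|h|_{30}\le\delta^{1/2}$. Its fixed point satisfies $|h|_{30}\le C\delta$.

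For $\omega\ne1$ the fixed point is $C^1$ in $\omega$ by the implicit function theorem, and
\[
\big(\cL_\omega+\mathcal N_\omega'(h)\big)\partial_\omega u_\omega=\big(2\omega(1-\phi_{u_\omega})^2-\partial_\omega B_\omega\big)u_\omega .
\]
As $\omega\to1$, the right-hand side tends to $2\Omega^2u_*$ in $\cC_{29}$. Hence $\partial_\omega u_\omega\to\cL^{-1}(2\Omega^2u_*)$ in $\cC_{20}$. So $u_\omega$ is $C^1$ across $\omega=1$, and the equation gives the other regularity statements.

The function $U=ru_\omega$ solves $U''=WU$, where
\begin{equation}\label{W}
W=V_\omega+O(\delta r^{-1}+r^{-2})\ge\tfrac12V_\omega\qquad\text{for } r\ge r_0,
\end{equation}
and $r_0$ is independent of $\omega$. Since $u_\omega>0$ for $r\le r_0$, the maximum principle gives $u_\omega>0$ everywhere.

For $\omega\le1$, \eqref{prof} means that $\E'(\Psi_\omega)=\omega\Q'(\Psi_\omega)$. Differentiating at $\omega=1$ gives $\cS''\partial_\omega\Psi_\omega=\Q'(\Psi_*)\neq0$. By Lemma \ref{le:coer}, $\Q_*'=\cS''[\partial_\omega\Psi_\omega,\partial_\omega\Psi_\omega]>0$.
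\end{proof}

For $\omega>1$ we measure the defect of $\Psi_\omega$ by
\[
E_\omega=rB_\omega u_\omega,\qquad A(\omega)=Lu_\omega(L),\qquad\Gamma(\omega)=A(\omega)^2/\ell^2 .
\]
For $\omega\le1$ we set these quantities equal to zero. Proposition \ref{pr:prof} gives $A+|dA/d\omega|\le CL^{-15}$.

\begin{lemma}\label{le:airy}
With norms in $L^2(0,\infty)$,
\begin{equation}\label{res}
\|rE_\omega\|_{L^2}\le CA,\qquad\|rE_\omega'\|_{L^2}+\|E_\omega\|_{L^2}\le C\sqrt\Gamma .
\end{equation}
As $\omega\downarrow1$,
\begin{equation}\label{wkb}
\log A^2\sim\log\Gamma\sim-2\pi Z/k ,
\end{equation}
and, locally uniformly in $y$,
\[
\ell^2(1-\Omega_\omega^2)(L+\ell y)\to-y,\qquad \ell^2A^{-1}E_\omega(L+\ell y)\to\mathsf E(y).
\]
The function $\mathsf E$ vanishes for $y\le-1$, decays exponentially, and satisfies $\int\mathsf E(y)\Ai(-y)\,dy>0$.
\end{lemma}
\begin{proof}
For $r\ge L/2$ we have $1-\Omega_\omega^2=V^0_\omega+O(L^{-2})$ and $W=V_\omega+O(L^{-2})$. In particular $\ell^2W=\frac12+o(1)$, uniformly for $r\ge L$. By Lemma \ref{le:ric}, $-\ell U'/U=2^{-1/2}+o(1)$ there. Hence $U(L+\ell y)/A\le Ce^{-y/2}$ for $y\ge-2$. Moreover this function converges in $C^1_{\rm loc}$ to the solution of
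\[
\mathsf U''=m(-y)\mathsf U,\qquad \mathsf U(y)=e^{-y/\sqrt2}\ \text{ for }y\ge0 .
\]
On the support of $B_\omega$ we have $|B_\omega|+\ell|B_\omega'|\le C\ell^{-2}(3+y)$. Therefore
\[
|E_\omega|+\ell|E_\omega'|\le CA\ell^{-2}(3+y)e^{-y/2}.
\]
Since $L^2=2Z\ell^3$, this gives \eqref{res}.

The limit of the rescaled defect is $\mathsf E=(m(-y)+y)\mathsf U=\mathsf U''+y\mathsf U$. Integrating by parts,
\[
\int_{-1}^\infty\mathsf E(y)\Ai(-y)\,dy=-\Ai'(1)\mathsf U(-1)-\Ai(1)\mathsf U'(-1).
\]
This is positive, because $\mathsf U>0>\mathsf U'$ and $\Ai(1)>0>\Ai'(1)$.

Finally, let $r=Ls\ge r_0$ with $0<s<1$. By \eqref{W} and Lemma \ref{le:ric}, $-U'/(kU)$ is bounded by $Cs^{-1/2}$ and converges to $\sqrt{1/s-1}$. Dominated convergence gives
\[
\log A\sim-kL\int_0^1\sqrt{1/s-1}\,ds=-\pi Z/k .
\]
Since $\log\ell=o(1/k)$, \eqref{wkb} follows.
\end{proof}

\begin{proposition}\label{pr:orb}
If $\eta$ is small, the solution is global. For $t\in\R$ it can be written as $\Psi=e^{-i\theta}(\Psi_\omega+z)$, with $\theta,\omega$ of class $C^1$ and $z=(v,w)$, in such a way that
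\begin{gather}
\int u_*\Im v=0,\qquad\Q'(\Psi_\omega)z=0,\label{orth}\\
|\omega-1|+\|z\|_H+\|z\|^2\le C\eta,\qquad\|z(0)\|\le C\eta .\label{orb}
\end{gather}
\end{proposition}
\begin{proof}
Define $\theta$ by $e^{i\theta}\int u_*\psi>0$, and put $\tilde z=(\tilde v,\tilde w)=e^{i\theta}\Psi-\Psi_*$. Then $\|\tilde z(0)\|\le C\eta$, and
\[
\cS(\Psi)-\cS(\Psi_*)=\tfrac12\cS''[\tilde z,\tilde z]+\int\Phi[\rho_1(\tilde z)]\rho(\tilde z)+\frac12\int|\nabla\Phi[\rho(\tilde z)]|^2+O\Big(\int u_*|\tilde v|^3+|\tilde v|^4\Big).
\]
Suppose that $\|\tilde z\|$ is small. By \eqref{newton} and \eqref{cubic}, the second and fourth terms are $O(\|\tilde z\|\,\|\tilde z\|_H^2)$. The third is nonnegative. The left-hand side is conserved and is $O(\eta^2)$. So Lemma \ref{le:coer} gives $\|\tilde z\|_H\le C\eta$.

Conservation of charge now gives $\Q(\tilde z)=\Q(\Psi)-\Q_*-\int\rho_1(\tilde z)=O(\eta)$. On the other hand,
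\[
\Q(\tilde z)=\int|\tilde v|^2-\Im\int\overline{\tilde v}\,(\tilde w+i\tilde v).
\]
Hence $\|\tilde z\|^2\le C\eta$. By continuity these bounds hold for all times.

Since $\Q_*'>0$, the equation $\Q'(\Psi_\omega)(\Psi_*+\tilde z-\Psi_\omega)=0$ determines $\omega$ as a $C^1$ function of $\tilde z\in L^2\times H^{-1}$, and $|\omega-1|\le C\|\tilde z\|_{-1}$. The proposition follows.
\end{proof}

By \eqref{newton}, \eqref{ampere} and \eqref{orb}, the potential of the solution satisfies
\begin{equation}\label{phi}
|\phi-\phi_*|+r|\phi'-\phi_*'|\le C\eta^{1/2}\jr^{-1},\qquad|\partial_t\phi|\le C\eta^{1/2}r^{-2}.
\end{equation}
To write the equation for $z$, put $\varphi(z)=\Phi[\rho_1(z)]-\mu(z)$, where the number $\mu(z)$ is determined by
\[
\int u_*^2\varphi(z)=\int u_*(\Im w+\Omega\Re v).
\]
We define the real-linear operators
\begin{equation}\label{A}
\begin{gathered}
\cK z=-i\varphi(z)\Psi_*+(0,\sn'(u_*)v),\\
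\cA z=\cA_0z+i\Omega z+\cK z=\mathbb J\big(\cS''z-\mu(z)\Q'(\Psi_*)\big).
\end{gathered}
\end{equation}
The operator $\cK$ gains both decay and regularity, so it is compact from $X_{-1}$ to $X_2$.

\begin{lemma}\label{le:eq}
Put $\chi=\dot\theta-\phi-\Omega_\omega$. Then
\begin{gather}
\dot z=\cA_0z+i(\dot\theta-\phi)z+\cK z+(0,B_\omega u_\omega)+\mathsf e,\qquad\|\mathsf e\|_1\le C\eta^{1/2}\|z\|_{-1},\label{eqz}\\
\|\chi\|_{L^\infty}+|\dot\theta-\omega|\le C\|z\|_{-1},\qquad|\dot\omega|\le C\|z\|_{-1}\big(\|z\|_{-1}+A(\omega)\big).\label{mod}
\end{gather}
\end{lemma}
\begin{proof}
From \eqref{KGM} and \eqref{prof}, $\dot z=\cA_0z+i(\dot\theta-\phi)z+\mathsf s$, where
\[
\mathsf s=i\chi\Psi_\omega+\big(0,\sn(u_\omega+v)-\sn(u_\omega)+B_\omega u_\omega\big)-\dot\omega\,\partial_\omega\Psi_\omega .
\]
By \eqref{newton}, $\chi=\dot\theta-\omega-\Phi[\rho_1(z)]+O(\eta^{1/2}\|z\|_{-1})$, and $r\partial_r$ of the remainder obeys the same bound. Differentiating the first condition in \eqref{orth} gives
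\[
\int u_*(u_\omega+\Re v)\chi=-\int u_*(\Im w+\Omega_\omega\Re v).
\]
Therefore $\dot\theta-\omega=\mu(z)+O(\eta^{1/2}\|z\|_{-1})$ and $\chi=-\varphi(z)+O(\eta^{1/2}\|z\|_{-1})$.

By the second condition in \eqref{orth}, $\Q(\Psi_\omega)+\Q(z)$ is constant. The terms $\cA_0z$ and $i(\dot\theta-\phi)z$ do not contribute to $\frac d{dt}\Q(z)$. Using \eqref{cubic} and \eqref{res}, we get
\[
c|\dot\omega|\le|\Q'(z)\mathsf s|\le C\|z\|_{-1}\|\mathsf s\|_1\le C\|z\|_{-1}\big(\|z\|_{-1}+A+|\dot\omega|\big).
\]
This proves \eqref{mod}. Then \eqref{eqz} follows from \eqref{cubic}.
\end{proof}

\section{A local decay estimate}\label{sec:dec}

The aim of this section is the following estimate.

\begin{proposition}\label{pr:main}
If $\eta$ is small, then $\displaystyle\int_0^\infty\big(\|z(t)\|_{-1}^2+\Gamma(\omega(t))\big)\,dt\le C\eta^{3/2}$.
\end{proposition}

We first show that the second term is controlled by the first with an arbitrarily small constant.

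\begin{lemma}\label{le:tunnel}
Let $\eps>0$. If $\eta$ is small enough, then for every $T>0$
\[
\int_0^T\Gamma(\omega(t))\,dt\le\eps\int_0^T\|z\|_{-1}^2\,dt+\eta^2 .
\]
\end{lemma}
\begin{proof}
The function $\Ai(-y)$ solves $\mathsf h''+y\mathsf h=0$. It is bounded, and its derivative is $O(|y|^{1/4})$ at infinity. After a smooth truncation at $|y|\sim n$, it therefore solves the same equation with an error $O(n^{-1/4})$ in $L^2$. By Lemma \ref{le:airy}, for every $\eps_1>0$ there is thus a real $\mathsf h\in C_c^\infty(\R)$ with
\[
\int\mathsf h\,\mathsf E\,dy=2,\qquad\|\mathsf h''+y\mathsf h\|_{L^2}\le\eps_1 .
\]
Put $h_\omega(r)=\sqrt\Gamma\,\mathsf h((r-L)/\ell)$ for $\omega>1$, and $h_\omega=0$ otherwise. In this proof $o(1)$ refers to $\eta\to0$, with $\mathsf h$ fixed. Since $A+|dA/d\omega|\le CL^{-15}$, the map $\omega\mapsto rh_\omega\in H^1(0,\infty)$ is $C^1$, and it is $O(L^{-10})$ together with its derivative. Moreover, by Lemma \ref{le:airy} and $L^2=2Z\ell^3$,
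\begin{gather*}
\int h_\omega E_\omega\,dr=(2+o(1))\Gamma,\qquad\|h_\omega/r\|_{L^2}=o(1)\sqrt\Gamma,\\
\big\|r\big(h_\omega''-(1-\Omega_\omega^2)h_\omega\big)\big\|_{L^2}\le(C\eps_1+o(1))\sqrt\Gamma .
\end{gather*}
Let $(d_1,d_2)=\cK z+\mathsf e$, which has norm $O(\|z\|_{-1})$ in $X_1$. Equation \eqref{eqz} gives
\[
\partial_t(w-i\Omega_\omega v)=\Delta v-(1-\Omega_\omega^2)v+B_\omega u_\omega+i\chi(w-i\Omega_\omega v)-i\dot\omega(\partial_\omega\Omega_\omega)v+d_2-i\Omega_\omega d_1 .
\]
Define $I(t)=\Re\int_0^\infty h_\omega\,(w-i\Omega_\omega v)\,r\,dr$. The estimates above and \eqref{mod} give
\[
\dot I\ge2\Gamma-C\eps_1\sqrt\Gamma\,\|z\|_{-1}-o(1)\big(\Gamma+\|z\|_{-1}^2\big)\ge\Gamma-\eps\|z\|_{-1}^2 ,
\]
if we choose first $\eps_1$ and then $\eta$ small. Since $1/L\le C\eta$, we have $|I|\le\eta^2/2$. Integration in time concludes the proof.
\end{proof}

Next we record a virial identity and an equipartition identity on the half-line. We denote by $\langle\cdot,\cdot\rangle$ the real scalar product of $L^2(0,\infty)$.

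\begin{lemma}\label{le:vir}
Let $(\sv,\sw)$ be continuous in time with values in $H_0^1\times L^2(0,\infty)$, and let $(g_1,g_2)$ be locally integrable in time with values in the same space. Assume that
\begin{equation}\label{half}
\partial_t\sv+i\phi\sv=\sw+g_1,\qquad\partial_t\sw+i\phi\sw=\sv''-\sv+g_2 .
\end{equation}
Let $\alpha\in C_b^3$ and $\gamma\in C_b^2$ be real, with $\alpha(0)=0$, and put $\mathsf P=\alpha\partial_r+\alpha'/2$. Then
\begin{align*}
-\frac d{dt}\langle\sw,\mathsf P\sv\rangle&=\int\Big(\alpha'|\sv'|^2-\frac{\alpha'''}4|\sv|^2-\alpha\phi'\Im(\bar\sw\sv)\Big)dr-\langle g_2,\mathsf P\sv\rangle-\langle\sw,\mathsf Pg_1\rangle,\\
\frac d{dt}\langle\sw,\gamma\sv\rangle&=\int\Big(\gamma\big(|\sw|^2-|\sv'|^2-|\sv|^2\big)+\frac{\gamma''}2|\sv|^2\Big)dr+\langle g_2,\gamma\sv\rangle+\langle\sw,\gamma g_1\rangle .
\end{align*}
\end{lemma}
\begin{proof}
For $\phi=0$ and smooth solutions, integrate by parts, using that $\mathsf P$ is skew-symmetric. The identities extend to the energy space by density. Then treat $-i\phi(\sv,\sw)$ as a source, and use $[\mathsf P,\phi]=\alpha\phi'$.
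\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:main}]
By Lemma \ref{le:tunnel} it is enough to estimate $\int\|z\|_{-1}^2$. Suppose that the estimate fails. Then there are solutions with $\eta_n\to0$, and times $T_n$, such that
\[
M_n^2:=\int_0^{T_n}\|z_n\|_{-1}^2\,dt>n\,\eta_n^{3/2}.
\]
By Lemma \ref{le:tunnel},
\begin{equation}\label{Gsmall}
M_n^{-2}\int_0^{T_n}\Gamma(\omega_n)\,dt\to0 .
\end{equation}
We usually omit the index $n$, and $o(1)$ now refers to $n\to\infty$ with the other parameters fixed. Put
\[
\zeta=(\zeta_1,\zeta_2)=M_n^{-1}\mathbf 1_{[0,T_n]}\,z,\qquad(\sv,\sw)=e^{-i\theta}r\zeta,\qquad\|h\|_*^2=\int_\R\int_0^\infty\frac{|h|^2}{\jr^2}\,dr\,dt .
\]
The quantity $\|\sv\|_*+\|\sv'\|_*+\|\sw\|_*$ is equivalent to $\|\zeta\|_{L^2(\R;X_{-1})}=1$. We shall prove that it tends to zero.

\smallskip
\emph{Step 1: localization in frequency.}
We write $\hat h(\tau)=\int e^{i\tau t}h(t)\,dt$. Let $K$ satisfy $\hat K\in C_c^\infty(\R)$, and let $\sv_K=K*\sv$ and $\sw_K=K*\sw$ be convolutions in time. Let $\alpha,\gamma$ be supported in $r\ge R\ge1$, with $|\alpha|+r|\alpha'|+r^2|\gamma|\le C$. Put $\beta_n=\|\cK\zeta\|_{L^2(\R;X_2)}$, which is bounded. We claim that
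\begin{align}
\iint\Big(\alpha'|\sv_K'|^2-\frac{\alpha'''}4|\sv_K|^2-\alpha\phi_*'\Im(\bar\sw_K\sv_K)\Big)&=O(\beta_n/R)+o(1),\label{I1}\\
\iint\Big(\gamma\big(|\sw_K|^2-|\sv_K'|^2-|\sv_K|^2\big)+\frac{\gamma''}2|\sv_K|^2\Big)&=O(\beta_n/R)+o(1).\label{I2}
\end{align}
Indeed, by \eqref{eqz}, $(\sv_K,\sw_K)$ solves \eqref{half}. We integrate the identities of Lemma \ref{le:vir} over $\R$, and we replace $\phi'$ by $\phi_*'$ using \eqref{phi}. The source has five parts.
\begin{enumerate}
\item The term $\cK z$ contributes $O(\beta_n/R)$.
\item The term $\mathsf e$ contributes $O(\eta^{1/2})$.
\item The defect $E_\omega$ appears only in $g_2$. We move $\mathsf P$ onto it. By \eqref{res}, $\|r\mathsf PE_\omega\|_{L^2}+\|r\gamma E_\omega\|_{L^2}\le C\sqrt\Gamma$. So it contributes $o(1)$, by \eqref{Gsmall}.
\item The jumps at $t=0$ and $t=T_n$ contribute at most
\[
CM_n^{-2}\sup_t\|z\|\,\sup_t\|z\|_H\le C\eta^{3/2}M_n^{-2}=o(1).
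\]
Here we use \eqref{orb} and the bound $\|\mathsf P\sv\|_{L^2}+\|\gamma\sv\|_{L^2}\le C\|\sv'\|_{L^2}$, which follows from Hardy's inequality.
\item The commutator of $\phi$ with the convolution has kernel $K(t-t')(\phi(t)-\phi(t'))$. By \eqref{phi}, for $r\ge1$ this kernel and its derivative in $r$ are bounded by $C\eta^{1/2}r^{-2}(1+|t-t'|)|K(t-t')|$. So it contributes $O(\eta^{1/2})$.
\end{enumerate}
This proves the claim. In the same way, the first equation of the system gives
\begin{equation}\label{I3}
\|\mathbf 1_{r>R}(\sw_K-\partial_t\sv_K)\|_*\le C\|\mathbf 1_{r>R}\,\sv/r\|_*+C\beta_n/R+o(1)\le C/R+o(1).
\end{equation}

\smallskip
\emph{Step 2: no radiation reaches infinity.}
Assume that $\hat K=0$ on $[-1,1]$. Take $\alpha=(1-R/r)_+^4$ and $\gamma=\alpha/r^2$. Then $\alpha'\ge4R\gamma$, $|\alpha'''|\le CRr^{-4}$ and $|\gamma''|\le Cr^{-4}$. By \eqref{I1},
\begin{equation}\label{s2}
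\iint\alpha'|\sv_K'|^2\le C\Big(\iint\gamma|\sv_K|^2\Big)^{1/2}+\frac CR+o(1).
\end{equation}
In particular $\iint\gamma|\sv_K'|^2\le C/R+o(1)$. Then \eqref{I2}, \eqref{I3} and Plancherel's theorem give
\[
\iint\gamma\,(\tau^2-1)|\hat K|^2|\hat\sv|^2\,dr\,d\tau\le C/R+o(1).
\]
Since $|\hat K|\le C(\tau^2-1)_+^{1/2}$, the Cauchy-Schwarz inequality yields $\iint\gamma|\sv_K|^2\le CR^{-1/2}+o(1)$. We insert this in \eqref{s2} and use that $\alpha'\ge c/r$ on $[2R,4R]$. We obtain
\[
\int_\R\int_{2R}^{4R}|\sv_K'|^2\,\frac{dr}r\,dt\le CR^{-1/4}+o(1).
\]
These bounds can be summed over dyadic values of $R$. Since $|\dot\theta-1|\le C\eta$, the functions $e^{i\theta}\sv_K'$ and $(e^{it}K)*(r\zeta_1)'$ differ by $o(1)$ in $\|\cdot\|_*$. Hence, if $R_n\to\infty$ slowly enough,
\begin{equation}\label{norad}
\int_\R\mathsf r_n(\lambda)\,d\lambda\le C,\qquad\mathsf r_n(\lambda):=|\hat K(1+\lambda)|^2\int_1^{R_n}\big|\big(r\hat\zeta_1(\lambda)\big)'\big|^2\,\frac{dr}r .
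\end{equation}

\smallskip
\emph{Step 3: if $\mathcal P$ is a compact real-linear operator from $X_{-1}$ to a Hilbert space, then $\mathcal P\zeta\to0$ in $L^2(\R)$.}
By \eqref{eqz}, \eqref{phi}, \eqref{res} and \eqref{Gsmall},
\[
\dot\zeta-\cA\zeta\to0\ \text{ in }L^2(0,T_n;X_{-1}),\qquad\|\zeta(0)\|_{-1}+\|\zeta(T_n)\|_{-1}\to0 .
\]
By \eqref{orth}, $\Q'(\Psi_*)\zeta\to0$ in $L^2(\R)$. For $\lambda\ge0$ put $\zeta^c=\int\cos(\lambda t)\zeta\,dt$ and $\zeta^s=\int\sin(\lambda t)\zeta\,dt$. These transforms commute with real-linear operators. Define
\begin{align*}
\mathsf p_n(\lambda)&=\|\mathcal P\zeta^c\|^2+\|\mathcal P\zeta^s\|^2,\\
\mathsf d_n(\lambda)&=\|\cA\zeta^c-\lambda\zeta^s\|_{-1}^2+\|\cA\zeta^s+\lambda\zeta^c\|_{-1}^2+|\Q'(\Psi_*)\zeta^c|^2+|\Q'(\Psi_*)\zeta^s|^2 .
\end{align*}
Then $\int_0^\Lambda\mathsf d_n\to0$ for every $\Lambda$. We must show that $\int_0^\infty\mathsf p_n\to0$.

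Let $X^\flat=\jr(L^2\times H^{-1})$. The operator $\cA$ is bounded from $X_{-1}$ to $X^\flat$, so the equation gives
\[
\int_\Lambda^\infty\big(\|\zeta^c\|_{X^\flat}^2+\|\zeta^s\|_{X^\flat}^2\big)d\lambda\le C\Lambda^{-2}+o(1).
\]
By compactness, $\|\mathcal Pz\|\le\eps\|z\|_{-1}+C_\eps\|z\|_{X^\flat}$ for every $\eps>0$. Hence $\limsup_n\int_\Lambda^\infty\mathsf p_n\to0$ as $\Lambda\to\infty$.

So, if our assertion is false, there is $\Lambda$ such that $\int_0^\Lambda\mathsf p_n\ge c$ along a subsequence. Choose $K$ in Step 2 with $\hat K(\tau)\ne0$ for $1<|\tau|\le\Lambda+1$. Choose $\eps_n\downarrow0$ with $\int_0^\Lambda\mathsf d_n\le\eps_n$. Comparing integrals over $[0,\Lambda]$, we find $\lambda_n$ such that $\mathsf p_n(\lambda_n)>0$ and, at $\lambda=\lambda_n$,
\[
\|\zeta^c\|_{-1}^2+\|\zeta^s\|_{-1}^2+\eps_n^{-1}\mathsf d_n(\lambda)+\mathsf r_n(\lambda)+\mathsf r_n(-\lambda)\le C\,\mathsf p_n(\lambda).
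\]
We divide $(\zeta^c,\zeta^s)(\lambda_n)$ by $\sqrt{\mathsf p_n(\lambda_n)}$ and pass to a weak limit $(z^c,z^s)$ in $X_{-1}\times X_{-1}$, with $\lambda_n\to\lambda$. This limit is not zero, because $\mathcal P$ is compact. The function
\[
z_\infty(t)=(v,w)=z^c\cos\lambda t+z^s\sin\lambda t
\]
solves $\dot z_\infty=\cA z_\infty$. Both $z^c$ and $z^s$ satisfy \eqref{orth} with $\omega=1$.

Suppose that $\lambda>0$. Write $v=ae^{-i\lambda t}+\bar be^{i\lambda t}$ and $\varphi(z_\infty)=2\Re(ce^{-i\lambda t})$. Eliminating
\begin{equation}\label{elim}
w=\partial_tv-i\Omega v+i\varphi(z_\infty)u_*,
\end{equation}
we see that $(a,b,c)$ solves \eqref{modes} in $\R^3$. At infinity $a$ and $b$ vanish, and $c$ has a limit $c_\infty$. By weak lower semicontinuity, the bound on $\mathsf r_n(\pm\lambda_n)$ gives $\int_1^\infty|(ra)'|^2dr/r<\infty$, and the same for $b$ if $\lambda>2$. By Lemma \ref{le:modes}, $(a,b,c)-\frac{c_\infty}\lambda(u_*,-u_*,\lambda)$ is a trapped mode, so it is zero. Then $v(t)\in i\R u_*$, and \eqref{orth} forces $c_\infty=0$. By \eqref{elim}, $z^c=z^s=0$.

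Suppose that $\lambda=0$, and let $z=(v,w)$ be $z^c$ or $z^s$. Then $\cA z=0$. So $w=-i\Omega v+i\varphi(z)u_*$, and $-\Delta v+(1-\Omega^2)v$ is rapidly decreasing. By Lemma \ref{le:comp}, $z\in X$. By \eqref{A} and \eqref{orth}, $\cS''[z,z]=\mu(z)\Q'(\Psi_*)z=0$. Lemma \ref{le:coer} gives $z=0$.

In both cases we have a contradiction, and Step 3 is proved.

\smallskip
\emph{Step 4: conclusion.}
We apply Step 3 to $\cK$ and to the operator $z\mapsto\jr^{-2}v\in L^2$. This gives
\begin{equation}\label{loc}
\beta_n\to0,\qquad\|\sv/\jr\|_*\to0 .
\end{equation}
By \eqref{I3}, $\|\mathbf 1_{r>1}(\sw_K-\partial_t\sv_K)\|_*\to0$ for every $K$. It remains to exclude concentration at large distances, and here we use the Coulomb force.

Let $\alpha$ be smooth and nondecreasing, with $\alpha=0$ on $[0,1]$ and $\alpha=1$ on $[2,\infty)$. By \eqref{loc}, $\sv_K$ and $\sw_K$ tend to zero in $L^2(\R\times(1,2))$. So \eqref{I2} with $\gamma=\alpha'$ gives $\iint\alpha'|\sv_K'|^2\to0$. Now \eqref{I1} and Plancherel's theorem give
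\[
\iint\alpha\,|\phi_*'|\,\tau\,|\hat K(\tau)|^2|\hat\sv|^2\,dr\,d\tau\to0 .
\]
By \eqref{tail}, it follows that $\|\sv_K\|_*\to0$ whenever $\hat K$ is supported in $(0,\infty)$ or in $(-\infty,0)$. If $\hat K$ is supported in $[-\frac12,\frac12]$, we use \eqref{I2} with $\gamma=\alpha/r^2$. It gives
\[
\iint\gamma\,(1-\tau^2)|\hat K|^2|\hat\sv|^2\,dr\,d\tau\le o(1),
\]
and again $\|\sv_K\|_*\to0$. Finally, $\partial_t\sv$ is bounded in $\|\cdot\|_*$ apart from two negligible jumps. So the frequencies $|\tau|>\Lambda$ contribute at most $C\Lambda^{-2}+o(1)$ to $\|\sv\|_*^2$. We conclude that $\|\sv\|_*\to0$.

Now we apply Lemma \ref{le:vir} to $(\sv,\sw)$ itself on $[0,T_n]$. The sources and the boundary terms are $o(1)$, by the estimates in Step 1 and by \eqref{loc}. With $\alpha=\arctan r$ we have $|\alpha\phi'|\le C\jr^{-2}$, and so
\[
\|\sv'\|_*^2\le C\|\sv\|_*\big(\|\sv\|_*+\|\sw\|_*\big)+o(1)\to0 .
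\]
With $\gamma=\jr^{-2}$ we then get $\|\sw\|_*\to0$. This contradicts the normalization of $\zeta$.
\end{proof}

\section{Asymptotic stability and Gamow's law}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
The curve $\Psi_\omega$ is that of Proposition \ref{pr:prof}. Assertion (i) follows from Propositions \ref{pr:orb} and \ref{pr:main}.

By \eqref{eqz} and \eqref{res}, the function $\int\jr^{-2}(|\nabla v|^2+|v|^2+|w|^2)\,dx$ and its time derivative are both bounded by $C(\|z\|_{-1}^2+\Gamma)$. They are therefore integrable on $(0,\infty)$, and $\|z(t)\|_{-1}\to0$.

The function $\omega$ is Lipschitz, $\Gamma(\omega(t))$ is integrable, and $\Gamma$ is continuous and positive for $\omega>1$. Hence $(\omega(t)-1)_+\to0$. Since $A=0$ for $\omega\le1$, \eqref{mod} gives
\[
\Big|\frac d{dt}\min\{\omega,1\}\Big|\le C\|z\|_{-1}^2\quad\text{almost everywhere}.
\]
So $\omega(t)$ converges to some $\omega_+\le1$, and $|\omega_+-\min\{\omega(0),1\}|\le C\eta^{3/2}$. By \eqref{mod}, $\dot\theta$ has the same limit. This proves (ii).

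By \eqref{orth} and \eqref{orb},
\begin{equation}\label{Q0}
\Q(\Psi(0))=\Q(\Psi_{\omega(0)})+\Q(z(0))=\Q(\Psi_{\omega(0)})+O(\eta^2).
\end{equation}
Since $\Q(\Psi_\omega)$ is increasing and of class $C^1$, (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamow}]
Put $\mathsf q(t)=\Q(\Psi_{\omega(t)})-\Q_*$. By \eqref{Q0}, $\mathsf q(0)=(1+o(1))q$, and by Theorem \ref{main}, $\lim_{t\to\infty}\mathsf q(t)\le0$. So $T$ is finite. On $[0,T]$ let $k(t)=\sqrt{\omega(t)^2-1}$. Then
\begin{equation}\label{kq}
k(t)^2=(2+o(1))\,\mathsf q(t)/\Q_*' .
\end{equation}

Since $k(t)\ge k(T)$ on $[0,T]$, Proposition \ref{pr:main} and \eqref{wkb} give
\[
T\exp\Big(-\frac{2\pi Z+o(1)}{k(T)}\Big)\le\int_0^T\Gamma\,dt\le1 .
\]

For the opposite inequality, fix $\sigma'\in(\sigma,1)$ and let $T'$ be the last time before $T$ at which $\mathsf q=\sigma'q$. On $[T',T]$ we have $k(t)\le k(T')$. By \eqref{mod}, Proposition \ref{pr:main} and \eqref{wkb},
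\[
(\sigma'-\sigma)q\le C\int_{T'}^T\big(\|z\|_{-1}^2+A^2\big)dt\le C\eta^{3/2}+CT\exp\Big(-\frac{2\pi Z+o(1)}{k(T')}\Big).
\]
Here $\eta^{3/2}=o(q)$. By \eqref{kq}, $\log q=o(1/k(T))$ and $k(T)/k(T')\to\sqrt{\sigma/\sigma'}$. Hence
\[
\liminf_{\eta\to0} k(T)\log T\ge2\pi Z\sqrt{\sigma/\sigma'}.
\]
Letting $\sigma'\downarrow\sigma$, we obtain $k(T)\log T\to2\pi Z=\Q_*/2$. The second formula in the statement follows from \eqref{kq}.
\end{proof}

\begin{remark}
Theorem \ref{gamow} can be rewritten as $\omega(T)-1\sim\Q_*^2/(8\log^2T)$. An overcharged wave therefore looks like a standing wave of frequency above the mass for a time longer than any power of $1/q$. We expect that, for localized overcharged data, $\omega_+=1$ exactly and this law holds for all large times. We have proved only that $1-C\eta^{3/2}\le\omega_+\le1$.

Our results concern radial perturbations and nonlinearities of at most cubic growth. They apply to minimizers of $\cS$, and they do not assert the stability of the pure power waves of \cite{A}, which are limits of mountain pass solutions.
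\end{remark}

\end{document}
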